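\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjx}[thmx]{Conjecture}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\p}{\partial}
\newcommand{\wS}{\widetilde S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
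\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\MA}{\operatorname{MA}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Invariant subvarieties of non-abelian monodromy]{Isotropic Subvarieties and Invariant Surfaces of Non-abelian Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monodromy of a smooth projective family over a quasi-projective base acts on the character variety of a fiber. We prove, in every rank and every relative dimension, that this action is linearizable on each invariant subvariety on which the Goldman form vanishes. We then classify the invariant surfaces on which it is not linearizable. Their normalizations are tori or Fricke cubics, and the action comes from the Legendre family or from the sixth Painlev\'e equation through a morphism to the modular curve. The main tool is a plurisubharmonic degree of isotropic subvarieties, whose variation is governed by the non-abelian Kodaira--Spencer map.
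\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Non-abelian monodromy}
Let $\mathcal X\to S$ be a smooth projective family with connected fibers over a smooth connected quasi-projective complex variety, and fix $0\in S$. The group $\Gamma:=\pi_1(S,0)$ acts by algebraic automorphisms on the character variety
$$\M:=\mathrm{Hom}(\pi_1(X_0),\mathrm{GL}(n,\C))/\!\!/\mathrm{GL}(n,\C).$$
This action is the \textbf{non-abelian monodromy}. It is the holonomy of the isomonodromic foliation.

The Hitchin--Simpson correspondence \cite{Hit,Sim} turns each leaf of this foliation into a real analytic family of Higgs bundles. Hu, Sun and Zuo \cite{HSZ} showed that the anti-holomorphic derivative of this family is conjugate to the \textbf{non-abelian Kodaira--Spencer class}
$$\Theta=\theta_*\circ\rho_{KS}(\p/\p t).$$
The vanishing of $\Theta$ has since been studied in \cite{CTW,HSYZ,HShZ}. Lam and Litt \cite{LL} proved that all $\Gamma$-orbits are bounded when $\Theta$ vanishes identically. Here we use $\Theta$ to constrain the monodromy when it does not vanish.

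\subsection{Invariant subvarieties}
As observed in \cite{HSZ}, the isomonodromic foliation generalizes the Betti foliation of an abelian scheme. Diophantine applications of the Betti foliation, such as \cite{CGHX}, depend on knowing its invariant subvarieties, and this knowledge comes from Deligne's semisimplicity theorem \cite{Del}.

\begin{quest}
Which algebraic subvarieties of $\M$ can be invariant under $\Gamma$, and how can $\Gamma$ act on them?
\end{quest}

One expects them to have a geometric origin; see \cite{Lit,Inv}. There are results for particular families, for instance on dense orbits for Lefschetz pencils \cite{KPS,Ban} and on the dynamics of Painlev\'e VI \cite{CL}. We consider arbitrary families and prove non-abelian counterparts of two classical facts about an invariant subspace $L\subset H^1(X_0,\mathbb Q)$:
\begin{itemize}
\item if the polarization vanishes on $L$, then the monodromy on $L$ is finite;
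\item if $\dim L=2$ and the monodromy on $L$ is infinite, then $L$ comes from a family of elliptic curves.
\end{itemize}
Subvarieties are always closed and irreducible. We do not assume that they contain a unitary point, a variation of Hodge structure, or any point with bounded orbit.

\subsection{Isotropic subvarieties and the first main result}
A subvariety $Z\subset\M$ is \textbf{isotropic} if the Goldman form $\Omega$ vanishes on it (see Section \ref{form}). An action on $Z$ is \textbf{linearizable} if $Z$ has an equivariant closed embedding into a finite-dimensional linear representation. Equivalently, the elements of the group have uniformly bounded degree on $Z$.

\begin{thmx}[=Theorem~\ref{main1}]\label{A}
The action of $\Gamma$ on every invariant isotropic subvariety of $\M$ is linearizable.
\end{thmx}

A group of monomial transformations has bounded degree only if it is finite, so for subtori in rank one this is the first classical fact. In higher rank it implies, for example, that no polynomial automorphism of $\mathbb A^k$ with unbounded degree growth occurs in non-abelian monodromy (Remark \ref{henon}).

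The proof reduces to families of curves. Let $E_t(x)$ be the energy of the harmonic metric of $x\in\M$ on the curve $X_t$. The function $\sqrt{E_t}$ is plurisubharmonic and has logarithmic growth. With $dd^c=i\p\bar\p$, we define the \textbf{Hodge degree} of a subvariety $Z$ of dimension $k\ge1$ by
$$V_Z(t):=2^k\int_Z\big(dd^c\sqrt{E_t}\big)^k\in(0,\infty).$$

\begin{thmx}[=Theorem~\ref{psh}]\label{B}
If $Z$ is isotropic, then $V_Z^{-2/k}$ is plurisuperharmonic on the base of any holomorphic family of marked compact Riemann surfaces.
\end{thmx}

No invariance is assumed here. For a Lagrangian subtorus in rank one, $V_Z^{-2/k}$ is a multiple of $(\det\Im\tau)^{1/k}$, where $\tau$ is a period matrix. Theorem \ref{B} is thus a non-linear version of the subharmonicity of isotropic determinants in the Kontsevich--Forni formula \cite{For}. For a single representation, Toledo \cite{Tol} proved that the energy is plurisubharmonic, and Kim, Wan and Zhang \cite{KWZ} proved that its reciprocal is plurisuperharmonic. Miyachi \cite{Miy} had proved the latter for extremal length.

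The energy is not plurisubharmonic in $(t,x)$ jointly. Our observation is that one can compute with both the complex structure of the base and its conjugate. On an isotropic subvariety, the sum of the two resulting curvatures is the squared norm of a component of $\Theta$, up to a positive constant.

\subsection{Invariant surfaces and the second main result}
A \textbf{Fricke cubic} is an affine surface
$$x^2+y^2+z^2+xyz=ax+by+cz+d.$$
The even words in its three Vieta involutions form a copy of $\pi_1(\mathbb P^1\setminus\{0,1,\infty\})$. This action is the monodromy of the sixth Painlev\'e equation \cite{CL}.

\begin{thmx}[=Theorem~\ref{main2}]\label{C}
Let $Z\subset\M$ be an invariant surface on which the action is not linearizable, and let $Y$ be its normalization. After replacing $S$ by a finite \'etale cover, there is a dominant morphism $\lambda:S\to\mathbb P^1\setminus\{0,1,\infty\}$ such that one of the following holds.\\
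(i) $Y\cong(\C^*)^2$, and the action on $H_1(Y,\Z)$ is the pullback by $\lambda$ of the monodromy of the Legendre family.\\
(ii) $Y$ is a Fricke cubic, and the action on $Y$ is the pullback by $\lambda$ of the monodromy of Painlev\'e VI.
\end{thmx}

Both cases occur (Example \ref{occur}). The identification of $Y$ uses work of Cantat \cite{Can} and Abboud \cite{Abb1,Abb2} on surface automorphisms. It is close to Abboud's characterization of the torus and of smooth Fricke cubics in \cite{Abb2}. Birational geometry alone allows many other surfaces and groups. We use Hodge theory to exclude them and to construct $\lambda$.

Our results fall short of a full non-abelian semisimplicity theorem. We do not prove that linearizable actions are finite, and we do not treat subvarieties on which $\Omega$ is degenerate but non-zero. We expect the following.

\begin{conjx}
The Goldman form is generically non-degenerate on each component of the Zariski closure of a $\Gamma$-orbit.
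\end{conjx}

\section{Preliminaries}

\subsection{The Goldman form and reduction to curves}\label{form}
Let $Z\subset\M$ be a subvariety of dimension $k\geq1$. Let $Z^\circ$ be the set of smooth points near which $Z$ is represented by a direct sum $\bigoplus_i\rho_{i,x}$ of holomorphic families of irreducible representations. Direct sum maps between character varieties are finite, and irreducible characters lift locally to representations. Hence $Z^\circ$ contains a dense Zariski open subset of $Z$. The space $T_xZ^\circ$ embeds in $\bigoplus_iH^1(X_0,\End\rho_{i,x})$, and
$$\Omega(a,b):=\int_{X_0}\tr(a\wedge b)\wedge c_1(\mathcal O(1))^{\dim X_0-1}$$
is a holomorphic $2$-form on $Z^\circ$. Here we have fixed an embedding $\mathcal X\subset S\times\mathbb P^m$. We call $Z$ isotropic if this form is zero. If $Z$ is invariant, then so are $Z^\circ$ and $\Omega$.

Smooth linear curve sections of the fibers are parametrized by a dense open subset $S'$ of $S\times\mathrm{Gr}$, where $\mathrm{Gr}$ is a Grassmannian. The map $\pi_1(S')\to\Gamma$ is surjective. By the Lefschetz theorem, $\M$ embeds equivariantly in the character variety of a curve section, and this embedding preserves $\Omega$. \textbf{From now on the fibers are curves.} We return to the original base only to descend the morphism $\lambda$.

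\subsection{Degrees}
Embed $\M$ in an affine space by trace functions $x_1,x_2,\dots$, and put $\phi:=1+\log(1+|x|^2)$. For an automorphism $\gamma$ of $Z$, let
$$\deg\gamma:=(2\pi)^{-k}\int_Zdd^c(\phi\circ\gamma)\wedge(dd^c\phi)^{k-1}.$$
For a general affine function $\ell$, this is the degree of the zero divisor of $\ell\circ\gamma$ on the normalized projective closure of $Z$. It is therefore also the degree of the polar divisor.

If $\deg$ is bounded on a group, then the functions $x_i\circ\gamma$ have bounded poles at infinity. They span a finite-dimensional invariant space generating $\mathcal O(Z)$, so the action is linearizable. The converse is clear. Boundedness of degrees is unaffected by equivariant generically finite rational maps and by passing to a subgroup of finite index. We call $\gamma$ \textbf{loxodromic} if $\deg\gamma^m$ grows exponentially.

\subsection{Harmonic metrics and energy}
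Let $D$ be a semisimple flat connection on a compact Riemann surface. A harmonic metric gives $D=\nabla+\psi$, with $\nabla$ unitary and $\psi=\theta+\theta^\dagger$ Hermitian. Here $\dagger$ is the adjoint combined with conjugation of forms. On endomorphism-valued $1$-forms, put
$$\langle a,b\rangle:=\int\tr(a\wedge *b^\dagger),\qquad ja:=*a^\dagger.$$
Let $D''=\bar\p+\operatorname{ad}\theta$. The Laplacian of $D$ is twice that of $D''$ \cite{Sim}. Their common space $\mathcal H$ of harmonic $1$-forms is preserved by the antilinear isometry $j$, and
\begin{equation}\label{j}
\langle a,jb\rangle=-\Omega(a,b).
\end{equation}

The \textbf{energy} $\|\psi\|^2$ defines a function $E$ on $\wS\times\M$, where $\wS$ is the universal cover. It satisfies $E(\gamma t,\gamma x)=E(t,x)$. By the implicit function theorem, applied to each irreducible summand, it is smooth on $\wS\times Z^\circ$. We write
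$$E_t=E(t,\cdot),\qquad u_t=\sqrt{E_t},\qquad \omega_t=dd^cE_t.$$

\begin{lemma}\label{growth}
The function $E$ is continuous. Locally uniformly in $t$, there is a constant $A$ such that $u_t\le A\phi$ and $\phi\le A(u_t+1)$.
\end{lemma}
\begin{proof}
These facts are standard. By the Bochner inequality, the equivariant harmonic map has Lipschitz constant $O(u_t)$. Each trace function is therefore at most $ne^{Cu_t}$ in absolute value.

Conversely, consider the least size of the matrices of a symmetric generating set, among representations with character $x$. It is semialgebraic in $x$ and locally bounded by Kempf--Ness theory, so it is polynomially bounded. A piecewise geodesic equivariant map on a fixed triangulation then has energy $O(\phi^2)$.

The infimum of the energy of a representation depends only on its character. Bounded representatives and fixed test metrics thus give upper semicontinuity. The Lipschitz bound and the Arzel\`a--Ascoli theorem give lower semicontinuity.
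\end{proof}

\subsection{Pluripotential theory}
We take Bedford--Taylor products \cite{BT} on a resolution of $Z$. All potentials will be locally bounded, so these products do not charge proper analytic subsets. We use three facts.

\smallskip\noindent
\textbf{(P1)} If $a_i\le b_i+O(1)$ are continuous plurisubharmonic exhaustions, then
$$\int dd^ca_1\wedge\dots\wedge dd^ca_k\le\int dd^cb_1\wedge\dots\wedge dd^cb_k.$$
To see this, apply Stokes' theorem to $\max(a_i+C,(1+\epsilon)b_i)$, one index at a time.

\smallskip\noindent
\textbf{(P2)} If $u\ge0$ is such an exhaustion and $T$ is a closed positive current of bidimension $(l,l)$, then \cite[III.5]{Dem}
$$\int_{u<r}T\wedge(dd^cu^2)^l=(2r)^l\int_{u<r}T\wedge(dd^cu)^l.$$

\smallskip\noindent
\textbf{(P3)} Let $\alpha$ be a smooth closed semipositive $(1,1)$-form of positive volume on a compact K\"ahler $k$-fold, and write $\MA(w)=(\alpha+dd^cw)^k$. By \cite{DDL}, the bounded $\alpha$-plurisubharmonic functions carry a metric $d_1$ with
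$$C_k^{-1}\!\int|w-w'|\MA(w)\le d_1(w,w')\le\int(w-w')_+\MA(w')+\int(w'-w)_+\MA(w).$$
For the upper bound, recall that $d_1=I(w)+I(w')-2I(P)$, where $I$ is the Monge--Amp\`ere energy and $P$ is the envelope of $\min(w,w')$. One then uses the following inequalities from \cite[Section 2]{DDL}:
$$I(w)-I(P)\le\int(w-P)\MA(P),\qquad \MA(P)\le1_{P=w}\MA(w)+1_{P=w'}\MA(w').$$

\begin{lemma}\label{liouville}
Let $\Gamma'\subset\Gamma$ be a normal subgroup with finite or virtually cyclic quotient. Every continuous positive $\Gamma'$-invariant plurisuperharmonic function on $\wS$ is constant.
\end{lemma}
\begin{proof}
A $\Gamma$-invariant function of this kind extends to a compactification of $S$, so it is constant. After a finite cover, we may assume $\Gamma/\Gamma'=\Z$. A general point of $S$ lies on a smooth curve whose fundamental group surjects onto $\Gamma$. Give this curve a conformal metric with cylindrical ends. Its $\Z$-cover is complete and has at most quadratic area growth, so it is parabolic. The function is constant on this cover. By continuity it is $\Gamma$-invariant on $\wS$.
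\end{proof}

\section{Deformation of the energy}
In this section $t$ is the coordinate of a holomorphic disc in the base. Constants are locally uniform in $t$ and independent of $x\in Z$.

\subsection{The Hessian and the Kodaira--Spencer class}
Represent $X_t$ by a Beltrami differential $\mu_t=t\eta+O(t^2)$ which is holomorphic in $t$. Our convention is that $\alpha+\mu_t(\alpha)$ has type $(1,0)$ on $X_t$ if $\alpha$ has type $(1,0)$ on $X_0$. Fix $x\in Z^\circ$, and use only endomorphisms preserving its irreducible summands. The $(0,1)$-form $\eta(\theta)$ is $D''$-closed, so
$$\eta(\theta)=\Theta+D''g,\qquad\Theta\in\mathcal H.$$
This $\Theta$ represents the non-abelian Kodaira--Spencer class. Versions of the following formulas appear in \cite{Hit,Tol,Tos,CTW}, and the variation of the harmonic metric is computed in \cite{HSZ}. We give a proof because the exact constants matter.

\begin{proposition}\label{hess}
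Let $z$ be the coordinate of a holomorphic disc in $Z^\circ$ through $x$, with tangent vector $a\in\mathcal H$. At $t=z=0$,
\begin{align*}
\p_zE&=\langle a,\psi\rangle,&\p_tE&=-2\langle\eta(\theta),\psi\rangle,\\
\p_z\p_{\bar z}E&=\tfrac12\|a\|^2,&\p_t\p_{\bar z}E&=-2\langle\eta(\theta),a\rangle=-2\langle\Theta,a\rangle,\\
\p_t\p_{\bar t}E&=4\|\Theta\|^2,&\p_t\p_zE&=-2\langle\eta(\theta),a^\dagger\rangle=-2i\langle\Theta,ja\rangle.
\end{align*}
All first and second derivatives of $E$ in $t,\bar t$ are $O(E)$.
\end{proposition}
\begin{proof}
The squared norm on $X_t$ of a Hermitian form $\xi$ is
$$\|\xi\|^2-4\Re\langle\mu_t(\xi^{1,0}),\xi^{0,1}\rangle+4\|\mu_t(\xi^{1,0})\|^2+O(|t|^3).$$
Represent the disc by flat connections $D+za+z^2b+\cdots$. A change of metric amounts to conjugation by $e^s$ with $s$ Hermitian. To second order, the resulting connection is
$$D+za+Ds+z^2b+z[a,s]+\tfrac12[Ds,s].$$
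Put $a_z=(za+\bar za^\dagger)/2$. The first variation of the Hermitian part is $a_z+\nabla s$. Harmonicity gives $\langle\nabla s,\psi\rangle=0$, and the first derivatives follow.

Since $\langle[\,\cdot\,,s],\psi\rangle=\langle\,\cdot\,,[\psi,s]\rangle$, the quadratic part of the energy is
$$\|a_z\|^2+\|Ds\|^2+2\Re\langle za,Ds\rangle-8\Re\langle t\eta(\theta),a_z+\nabla s\rangle+4|t|^2\|\eta(\theta)\|^2,$$
up to real parts of multiples of $t^2$ and $z^2$. The third term vanishes because $a$ is harmonic. By type,
$$\langle\eta(\theta),\nabla s\rangle=\langle\eta(\theta),D''s\rangle=\tfrac12\langle Dg,Ds\rangle.$$
The terms involving $s$ are therefore $\|Ds\|^2-4\Re\langle D(tg),Ds\rangle$. The operator $D^*D=\nabla^*\nabla+(\operatorname{ad}\psi)^*\operatorname{ad}\psi$ commutes with $\dagger$. Hence the minimum occurs at $s=tg+\bar tg^\dagger$ and equals $-\|Ds\|^2$. Its coefficient of $|t|^2$ is $-2\|Dg\|^2=-4\|D''g\|^2$. Thus
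$$\p_t\p_{\bar t}E=4\|\eta(\theta)\|^2-4\|D''g\|^2=4\|\Theta\|^2.$$
The other second derivatives are read off from the terms containing $a_z$, using $*\eta(\theta)=i\eta(\theta)$. Finally, at $z=0$ every coefficient is $O(E)$, since $\|D''g\|\le\|\eta(\theta)\|$.
\end{proof}

\begin{corollary}\label{basic}
(i) The function $u_t$ is plurisubharmonic on $Z$, and $u_{t'}\le e^{C|t-t'|}u_t$.\\
(ii) For $x\in Z$ and $\epsilon>0$, the function $1/(\epsilon+E(\cdot,x))$ is plurisuperharmonic.\\
(iii) On $Z^\circ$ we have $|\p_t(\p_z+\p_{\bar z})E|^2\le4\,\p_t\p_{\bar t}E\cdot\p_z\p_{\bar z}E$.
\end{corollary}
\begin{proof}
By continuity it suffices to work on $Z^\circ$. Part (i) follows from $|\p_zE|^2\le2E\,\p_z\p_{\bar z}E$ and $\p_tE=O(E)$. As $\bar\p\theta=0$, we have $\langle D''g,\theta^\dagger\rangle=0$, so $\p_tE=-2\langle\Theta,\theta^\dagger\rangle$. Hence $2|\p_tE|^2\le E\,\p_t\p_{\bar t}E$. This is the inequality of \cite{KWZ}, and it gives (ii). For (iii), use $a\perp ja$, which follows from \eqref{j}.
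\end{proof}

\subsection{The two curvatures of an isotropic subvariety}
Let $\Pi_+$ and $\Pi_-$ be the orthogonal projections onto $T_xZ$ and $jT_xZ$. Put
$$q:=\p_tE,\qquad\delta:=\|\psi-\Pi_+\psi\|^2.$$
The norm of the vertical differential of $E$ with respect to $\omega_t$ satisfies
\begin{equation}\label{grad}
|\p E_t|^2=2\|\Pi_+\psi\|^2=2E-2\delta.
\end{equation}
Lift $\p_t$ to the $(1,0)$-vector on the total space which is $dd^cE$-orthogonal to $Z$. Let $q_+$ be the derivative of $E$ along this lift, and $c_+$ the Levi form of $E$ on it. The function $c_+$ is known as the geodesic curvature \cite{Sch}. Define $\bar q_-$ and $c_-$ in the same way for the conjugate complex structure on the $t$-disc.

\begin{lemma}\label{two}
We have $c_\pm=O(E)$ and $q_\pm=-q+O(\sqrt{E\delta})$. If $Z$ is isotropic, then
$$c_++c_-=8\|\Theta-\Pi_+\Theta-\Pi_-\Theta\|^2\ge0.$$
\end{lemma}
\begin{proof}
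Choose coordinates $z_i$ whose tangent vectors at $x$ are orthonormal in $\mathcal H$. The first lift is $\p_t-2\sum_i(\p_t\p_{\bar z_i}E)\p_{z_i}$, and the second is obtained by replacing $t$ with $\bar t$. Proposition \ref{hess} gives
\begin{gather*}
c_\pm=4\|\Theta\|^2-8\|\Pi_\pm\Theta\|^2,\\
q_+=q+4\langle\eta(\theta),\Pi_+\psi\rangle,\qquad q_-=q+4\langle\eta(\theta),(\Pi_+\psi)^\dagger\rangle.
\end{gather*}
Now use $\psi^\dagger=\psi$ and $4\langle\eta(\theta),\psi\rangle=-2q$. By \eqref{j}, isotropy means that $T_xZ\perp jT_xZ$.
\end{proof}

\section{Isotropic subvarieties}

\subsection{Variation of the Hodge degree}
By Lemma \ref{growth}, Corollary \ref{basic}(i) and (P1), the function $V=V_Z$ is finite, positive and continuous. By (P2),
\begin{equation}\label{vol}
r^{-k}\int_{u_t<r}\omega_t^k\ \nearrow\ V(t)\qquad(r\to\infty).
\end{equation}
Where $E>0$, equation \eqref{grad} gives $(dd^cu_t)^k=(2u_t)^{-k}(\delta/E)\,\omega_t^k$. Therefore
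\begin{equation}\label{defect}
\int_{E_t>0}\frac\delta E\,E^{-k/2}\omega_t^k\le V(t).
\end{equation}

Choose a smooth function $\chi\ge0$ supported in $[1,2]$, positive on $(1,2)$, with $\int\chi=2/k$. For large $N$, put
$$F_N(E):=\frac1N\,\chi\Big(\frac{\log E}N\Big)E^{-k/2},\qquad\nu_N:=F_N(E_t)\,\omega_t^k,$$
$$W_N(t):=\int_Z\nu_N,\qquad Q_N(t):=\int_Z|q/E|^2\,\nu_N.$$
Integration by parts in the variable $E$ and \eqref{vol} show that $W_N\to V$ pointwise and locally boundedly.

\begin{proposition}\label{var}
If $Z$ is isotropic, then $W_N$ has locally bounded distributional Laplacian, and
$$\p_tW_N=\frac k2\int_Z\frac qE\,\nu_N+O(N^{-1/2}),\qquad \p_t\p_{\bar t}W_N\ge\frac{k(k+2)}4\,Q_N-O(N^{-1/2}).$$
\end{proposition}
\begin{proof}
The function $W_N$ is the fiber integral of $F_N(E)(dd^cE)^k$. Commuting $\p$ and $dd^c$ with fiber integration gives, for either sign,
\begin{align}
\p_tW_N&=\int_ZF_N'\,q_\pm\,\omega_t^k,\label{d1}\\
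\p_t\p_{\bar t}W_N&=\int_Z\Big((k+1)F_N'c_\pm+F_N''\big(|q_\pm|^2+c_\pm|\p E_t|^2\big)\Big)\omega_t^k.\label{d2}
\end{align}
To justify this across $Z\setminus Z^\circ$, note that $c_\pm$ is bounded on each sublevel set of $E$. There $E+C|t|^2$ is continuous and plurisubharmonic for both complex structures. So the products are defined by Bedford--Taylor theory, Stokes' theorem applies, and $Z\setminus Z^\circ$ carries no mass.

By \eqref{vol}, the integral of $E^{-k/2}\omega_t^k$ over $e^N\le E\le e^{2N}$ is $O(N)$. Terms containing a derivative of $\chi$ thus contribute $O(1/N)$. By \eqref{defect},
$$\int(\delta/E)\,\nu_N=O(1/N),\qquad\int(\delta/E)^{1/2}\,\nu_N=O(N^{-1/2}).$$
Up to these errors, we may replace $q_\pm$ by $-q$ and $|\p E_t|^2$ by $2E$. Then \eqref{d1} gives the first assertion, and \eqref{d2} becomes
$$\p_t\p_{\bar t}W_N=\frac k2\int_Z\frac{c_\pm}E\,\nu_N+\frac{k(k+2)}4\,Q_N+O(N^{-1/2}).$$
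Average over the two signs and apply Lemma \ref{two}.
\end{proof}

\begin{theorem}\label{psh}
If $Z$ is isotropic, then $V_Z^{-2/k}$ is plurisuperharmonic.
\end{theorem}
\begin{proof}
Proposition \ref{var} and the Cauchy--Schwarz inequality give, for fixed $\epsilon>0$,
$$(W_N+\epsilon)\,\p_t\p_{\bar t}W_N\ge\frac{k+2}k\,|\p_tW_N|^2-O(N^{-1/2}).$$
Since $W_N$ has bounded Laplacian, the chain rule applies and yields
$$\p_t\p_{\bar t}(W_N+\epsilon)^{-2/k}\le O_\epsilon(N^{-1/2}).$$
Let $N\to\infty$ and then $\epsilon\to0$. The argument uses only the family over a disc.
\end{proof}

\subsection{Invariant isotropic subvarieties}
If $Z$ is invariant, the Hodge degree is constant and $q/E$ is small on average at infinity. The measure used in this average depends on $t$. We use the metric $d_1$ to compare different values of $t$.

\begin{proposition}\label{close}
Let $Z$ be isotropic with $V_Z$ constant. Let $t_0,t_1\in\wS$, and write $E_i,u_i,\omega_i$ for the objects at $t_i$. Along a sequence $r\to\infty$,
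$$\int_{u_0<r}|E_1-E_0|\,\omega_0^k=o(r^{k+2}).$$
\end{proposition}
\begin{proof}
Join $t_0$ to $t_1$ by finitely many small holomorphic discs. In this proof constants may depend on these discs. By Proposition \ref{var}, tested against cutoff functions, $Q_N\to0$ in $L^1$ on each disc.

\smallskip\noindent\textbf{Step 1: envelopes.}
Take $A$ as in Lemma \ref{growth}. For $R\ge1$, let $w_t$ be the largest plurisubharmonic function on the resolution of $Z$ such that
$$w_t\le E_t/R,\qquad w_t\le2A\phi+O(1).$$
The function $2A\phi-C_R$ is a competitor. So $w_t-2A\phi$ is a bounded potential for $\alpha=2A\,dd^c\phi$ on a resolution of the projective closure, and (P3) applies. The function equal to $u_t^2/R$ for $u_t\le R$ and to $2u_t-R$ otherwise is also a competitor. Hence
\begin{equation}\label{contact}
w_t=E_t/R\quad\text{on }\{u_t\le R\}.
\end{equation}
The $w_t$ are uniformly bounded above on a fixed ball. Compactness of normalized $\alpha$-plurisubharmonic functions gives $w_t\le2A\phi+C$, with $C$ independent of $R$. Thus the contact set $\{w_t=E_t/R\}$ lies in $\{u_t\le C_1R\}$. The measure $(dd^cw_t)^k$ is carried by the contact set, and there it is at most $R^{-k}\omega_t^k$.

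On the contact set of $w_t$ we have $w_{t'}-w_t\le(E_{t'}-E_t)/R$. For $t,t'$ in the same disc, Proposition \ref{hess} gives
$$|E_{t'}-E_t|\le2|q|\,|t-t'|+C|t-t'|^2E_t.$$
It follows from (P3) and \eqref{vol} that
\begin{equation}\label{dist}
R^{-1}d_1(w_t,w_{t'})\le2|t-t'|\big(G_R(t)+G_R(t')\big)+C|t-t'|^2,
\end{equation}
where
$$G_R(t):=R^{-k-2}\int_{u_t\le C_1R}|q|\,\omega_t^k=O(1).$$

\smallskip\noindent\textbf{Step 2: choice of radii.}
By Fubini's theorem,
$$\int_{e^{3N/5}}^{e^{4N/5}}G_R(t)\frac{dR}R\le C\int_{u_t\le C_1e^{4N/5}}\frac{|q|\,\omega_t^k}{\max(u_t,e^{3N/5})^{k+2}}\le C+CN\,Q_N(t)^{1/2}.$$
Indeed, the region $u_t\le e^{3N/5}$ contributes $O(1)$. On the remaining region, $\chi(N^{-1}\log E)$ is bounded below for large $N$. Divide by $N$ and integrate over the discs. We obtain one sequence $R\to\infty$ along which $G_R\to0$ almost everywhere on every disc.

Along this sequence, put $d(t,t')=\limsup R^{-1}d_1(w_t,w_{t'})$. This is a pseudometric. By \eqref{dist}, it is at most $C|t-t'|$ everywhere on a disc, and at most $C|t-t'|^2$ for $t,t'$ in a dense subset. The quadratic bound extends by continuity, and subdivision of a segment gives $d=0$. Thus $d(t_0,t_1)=0$.

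\smallskip\noindent\textbf{Step 3: conclusion.}
Choose $0<\epsilon\le1$ with $\epsilon u_1\le u_0$, and put $r=\epsilon R$. On $\{u_0<r\}$, equation \eqref{contact} holds at both $t_0$ and $t_1$. The lower bound in (P3) now gives
$$R^{-k-1}\int_{u_0<r}|E_1-E_0|\,\omega_0^k\le C_k\,d_1(w_{t_0},w_{t_1})=o(R),$$
as required.
\end{proof}

\begin{theorem}\label{main1}
The action of $\Gamma$ on an invariant isotropic subvariety $Z$ is linearizable.
\end{theorem}
\begin{proof}
We may assume $k\ge1$. The function $V=V_Z$ is $\Gamma$-invariant, so it is constant by Theorem \ref{psh} and Lemma \ref{liouville}. Fix $t_0$. Given $\gamma\in\Gamma$, put $t_1=\gamma^{-1}t_0$, so that $u_1=u_0\circ\gamma$. Since $2u_1\le r+E_1/r$, Proposition \ref{close} and \eqref{vol} give
$$\int_{u_0<r}u_1\,\omega_0^k\le(V+o(1))\,r^{k+1}$$
along a sequence of radii. Let $\beta=(r^2-E_0)_+^3$. By \eqref{grad}, $dd^c\beta\wedge\omega_0^{k-1}\le12r^4\omega_0^k$. Using (P2) and integrating by parts,
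\begin{align*}
\Big(\frac34\Big)^3r^{k+5}\int_{u_0<r/2}dd^cu_1\wedge(dd^cu_0)^{k-1}
&\le\int\beta\,dd^cu_1\wedge\omega_0^{k-1}\\
&\le12r^4\int_{u_0<r}u_1\,\omega_0^k.
\end{align*}
Hence $\int_Zdd^cu_1\wedge(dd^cu_0)^{k-1}\le29V$.

Let $A_0$ be the constant of Lemma \ref{growth} at $t_0$. Then $\phi\le A_0(u_0+1)$ and $\phi\circ\gamma\le A_0(u_1+1)$. By (P1),
$$\deg\gamma\le29\,(A_0/2\pi)^k\,V.$$
This bound does not depend on $\gamma$.
\end{proof}

\section{Invariant surfaces}
In this section $Z$ is a surface with normalization $Y$.

\subsection{Logarithmic poles}
\begin{lemma}\label{log}
The form $\Omega$ extends holomorphically to any resolution of $Y$. It has at most simple poles along the boundary of any normal crossing completion of this resolution.
\end{lemma}
\begin{proof}
By \eqref{j} and Proposition \ref{hess}, $\Omega\wedge\bar\Omega\le C\omega_t^2$. So $\Omega$ is locally square integrable and extends. By \eqref{vol} and Lemma \ref{growth}, $\int_{\phi<r}\Omega\wedge\bar\Omega=O(r^2)$. A Laurent term of order at most $-2$ along a boundary component would make this integral grow exponentially.
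\end{proof}

\begin{remark}\label{henon}
There is no non-zero logarithmic $2$-form on $\mathbb A^2$. Restricting to general planes, we see that any subvariety of $\M$ with normalization $\mathbb A^k$ is isotropic. If it is invariant, Theorem \ref{main1} applies to it.
\end{remark}

\subsection{The energy at infinity}
Put $y(z)=(-\log|z_1|,-\log|z_2|)$ for $z\in(\C^*)^2$. Let $\sigma\subset\R^2$ be an open convex cone. A \textbf{chart} over $\sigma$ is a holomorphic map $y^{-1}(\sigma)\to Z$ along which $\phi=O(1+|y|)$. For such a chart, define
$$m(t,y):=\max_{y(z)=y}u_t(z),\qquad e(t,y):=\lim_{R\to\infty}R^{-2}m(t,Ry)^2.$$
The function $m$ is convex in $y$ and has at most linear growth. Together with Corollary \ref{basic}(i), this shows that the limit exists locally uniformly. It is convex and homogeneous of degree two in $y$. It is also unchanged if $y(z)$ is altered by a bounded amount.

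\begin{lemma}\label{trop}
(i) For $\epsilon>0$, the function $1/(\epsilon+e(\cdot,y))$ is plurisuperharmonic.\\
(ii) Suppose the chart takes values in $Z^\circ$. On any holomorphic $t$-disc, for all $\zeta\in\C$ and $w\in\R^2$, we have in the sense of distributions
\begin{equation}\label{quad}
|\zeta|^2\p_t\p_{\bar t}e+2\Re(\zeta\,\p_t\p_we)+\p_w^2e\ge0.
\end{equation}
\end{lemma}
\begin{proof}
Part (i) follows from Corollary \ref{basic}(ii) by taking minima and limits. For (ii), apply Corollary \ref{basic}(iii) to the curves $\xi\mapsto(z_1e^{-w_1\xi},z_2e^{-w_2\xi})$. It shows that $E$ satisfies \eqref{quad} with one additional term, namely its second derivative in the corresponding angular direction. This operator has constant coefficients and nonnegative symbol in logarithmic coordinates. Its subsolutions are stable under torus translations, maxima and locally uniform limits. So $m^2$ is a subsolution. It is independent of the angles, and rescaling gives \eqref{quad}.
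\end{proof}

\subsection{Identification of the surface}
From now on, \textbf{$Z$ is invariant and the action is not linearizable}. Thus $\Omega\ne0$ by Theorem \ref{main1}. We freely pass to subgroups of finite index.

\begin{lemma}\label{lox}
Some element of $\Gamma$ is loxodromic on $Y$.
\end{lemma}
\begin{proof}
Suppose not. A finitely generated group of birational transformations of a surface, with unbounded degrees and no loxodromic element, preserves a fibration \cite[Section 6]{Can}. Resolve $Y$ and the finite base points of this fibration equivariantly. Complete the resulting surface $Y'$ by a normal crossing divisor $B$, so that the fibration is a morphism to a projective curve $C$ with connected general fiber $F$. By Lemma \ref{log}, $K+B$ is effective, so $(K+B)\cdot F\ge0$.

If $(K+B)\cdot F>0$, some linear system $|l(K+B)+l'F|$ is birational onto its image. Logarithmic pluricanonical forms are preserved by isomorphisms, also locally over $C$. So each $\gamma$ carries this system into a numerically equivalent one. The degrees are then bounded, which is a contradiction.

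Hence $(K+B)\cdot F=0$. As $B\cdot F>0$, the general fiber of $Y'\to C$ is $\C^*$. Let $C^\circ$ be the largest open set over which $Y'$ is an \'etale locally trivial $\C^*$-fibration. It is invariant. Pass to the cover of degree at most two which distinguishes the two ends of the fibers. Then $Y'|_{C^\circ}$ is the $\C^*$-bundle of a line bundle $L$ on $C$. We may assume that $\Gamma$ commutes with $\C^*$ and fixes each $b\in C\setminus C^\circ$. The order of vanishing at $b$ of the map $L\dashrightarrow\gamma^*L$ defines a homomorphism $n_b:\Gamma\to\Z$. If all $n_b$ vanish, then $\Gamma$ acts regularly on $\mathbb P(L\oplus\mathcal O)$ and fixes an ample class, so the degrees are again bounded.

Choose $b$ with $n_b\ne0$. A coordinate $z_1$ at $b$ and a fiber coordinate $z_2$ give a chart over $\{y_1>0\}$, on which
$$e\big(\gamma t,(1,y_2+n_b(\gamma))\big)=e\big(t,(1,y_2)\big).$$
By Lemmas \ref{trop}(i) and \ref{liouville}, $e$ is independent of $t$. So $e(t,(1,y_2))$ is periodic in $y_2$. But some regular function on $Z$ has a Laurent term $z_2^l$ with $l\ne0$. Cauchy's inequality and Lemma \ref{growth} then show that $e(t,(1,y_2))$ is unbounded. This is a contradiction.
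\end{proof}

\begin{proposition}\label{ident}
The surface $Y$ is $(\C^*)^2$ or a Fricke cubic.
\end{proposition}
\begin{proof}
\textbf{Step 1: the boundary.}
A normal affine surface with a loxodromic automorphism has a completion $\bar Y$, smooth near the boundary, whose boundary $B=\sum B_i$ is a chain or a cycle of smooth rational curves; see \cite{Abb1} and \cite[Section 1]{Abb2}. Since $Y$ is affine, $B$ is the support of an effective ample divisor $H$. For a chain, adjunction gives $(K+B)\cdot H<0$, contrary to Lemma \ref{log}. So $B$ is a cycle and $(K+B)\cdot H=0$. It follows that $\operatorname{div}\Omega=-B$. Since $\Omega$ is regular on a resolution of $Y$, the singularities are du Val.

\smallskip\noindent\textbf{Step 2: the affine structure at infinity.}
The divisors over $\bar Y$ along which $\Omega$ has a pole are the $B_i$ and those obtained by repeatedly blowing up nodes of $B$. Consequently, any two completions by cycles have a common refinement by blow-ups of nodes.

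Following \cite{GHK}, associate to each node a quadrant spanned by vectors $v_i,v_{i+1}$, and glue these quadrants by
$$v_{i-1}+v_{i+1}=-(B_i^2)\,v_i.$$
This gives a cone $\T$ with an integral affine structure away from its vertex. Blowing up a node only subdivides it. Thus $\Aut(Y)$ acts on $\T$ by integral affine maps. Every subdivision of $\T$ into at least three unimodular cones comes from a completion.

Assume that $Y\not\cong(\C^*)^2$. The kernel of the action on $\T$ extends to $\bar Y$ and preserves $H$, so it is a linear algebraic group. It contains no additive subgroup, because $Y$ has a non-zero logarithmic $2$-form. Its identity component is therefore a torus. A two-dimensional torus would give $Y\cong(\C^*)^2$. A one-dimensional torus would give a fibration invariant under a loxodromic element, which is impossible. So the kernel is finite.

Let $M\in\mathrm{SL}(2,\Z)$ be the holonomy of $\T$, and suppose $M\ne\pm1$. Lift the orientation-preserving automorphisms to the universal cover of $\T\setminus\{0\}$. Their linear parts lie in the centralizer of $M$, which is virtually cyclic. Those with trivial linear part are full turns. So the lifts form a virtually abelian group of rank at most two. Dividing by the infinite cyclic deck group shows that $\Aut(Y)$ is virtually cyclic. Corollary \ref{basic}(ii) and Lemma \ref{liouville} then give $u_t\circ\gamma=u_t$ for all $\gamma$. By (P1) the degrees are bounded, which is a contradiction.

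\smallskip\noindent\textbf{Step 3: the cubic.}
Thus $M=\pm1$, and $\T$ has total angle $l\pi$ for some integer $l\ge1$. It has a subdivision with $3l$ rays and all $B_i^2=-1$. The charge $12-\sum(3+B_i^2)=12-6l$ of the minimal resolution is nonnegative, and it vanishes only for toric pairs \cite{Fri}. Hence $l=1$ and $\T=\R^2/\{\pm1\}$.

In this completion $B$ is a triangle of $(-1)$-curves. The divisor $-K=B$ is ample and has square $3$. So $\bar Y$ is a cubic surface, smooth along a triangle of lines at infinity. Its affine equation has cubic part $xyz$, and smoothness at the vertices forces $x^2,y^2,z^2$ to occur. Translating and scaling the coordinates gives a Fricke cubic.
\end{proof}

\subsection{The period map}
We now have $\T=\R^2$ or $\R^2/\{\pm1\}$. After passing to a subgroup of index at most two, the action on $\T$ gives a homomorphism
$$\kappa:\Gamma\to\mathrm{PSL}(2,\Z).$$
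The pole orders of $x_i\circ\gamma$ are $O(\|\kappa(\gamma)\|)$. By Lemma \ref{lox}, $\kappa(\Gamma)$ contains a hyperbolic element.

Coordinates at a boundary node give a chart over the corresponding quadrant. On a refinement they change by monomials times units, so the functions $e$ agree on overlaps. Every ray is interior to a quadrant of some completion. We obtain an even function $e(t,v)$ on $\wS\times(\R^2\setminus\{0\})$. It is positive by Lemma \ref{growth}, and
$$e(\gamma t,\kappa(\gamma)v)=e(t,v).$$
After finitely many blow-ups of nodes, a given curve in $Y$ no longer passes through any node. Hence \eqref{quad} holds outside finitely many rays.

\begin{proposition}\label{period}
There is a non-constant holomorphic map from $\wS$ to the upper or lower half-plane which is equivariant for $\kappa$.
\end{proposition}
\begin{proof}
Put $p_v=1/e(\cdot,v)$. These functions are plurisuperharmonic by Lemma \ref{trop}(i). The area of $\{v:e(t,v)\le1\}$ equals $\frac12\int_{|v|=1}p_v(t)$. It is $\Gamma$-invariant, hence constant by Lemma \ref{liouville}. Equality therefore holds in all the mean value inequalities, and each $p_v$ is pluriharmonic.

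If $v$ is an eigenvector of a hyperbolic element of $\kappa(\Gamma)$, then $p_v$ is non-constant. By Lemma \ref{liouville}, the discrete group $\kappa(\Gamma)$ is not virtually cyclic. So it is non-elementary.

\smallskip\noindent\textbf{Claim:} The pseudometric $|\p\log p_v|^2$ on $\wS$ does not depend on $v$.

Work on a $t$-disc. Since $p_v$ is harmonic in $t$ and locally Lipschitz in $v$, all $t$-derivatives of $e$ are locally Lipschitz in $v$. The Hessian of $e$ in $v$ is a measure. Taking absolutely continuous parts in \eqref{quad}, we obtain at almost every $(t,v)$ a nonnegative real quadratic form in $(\zeta,w)$.

Harmonicity gives $\p_t\p_{\bar t}e=2|\p_te|^2/e$. Suppose $\p_te\ne0$. By Euler's relations, the value of the quadratic form at $(-e/\p_te,\,v)$ is $2e-4e+2e=0$. This vector therefore lies in its kernel. Pairing it with $(0,w)$ gives
$$\Re\frac{\p_w\p_te}{\p_te}=\frac{\p_we}e.$$
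Thus $\p_w|\p_te/e|^2=0$ almost everywhere; this is also clear where $\p_te=0$. The function $|\p_te/e|^2$ is locally Lipschitz, so the claim follows.

\smallskip
Write $p_v=\Im\tau_v$, with $\tau_v:\wS\to\mathbb H$ holomorphic. By the claim, all $\tau_v$ pull back the Poincar\'e metric to the same non-zero $\Gamma$-invariant pseudometric. Hence they differ from one map $\tau$ by elements of $\mathrm{PSL}(2,\R)$. For the same reason, $\tau$ is equivariant for some homomorphism $\kappa':\Gamma\to\mathrm{PSL}(2,\R)$.

Suppose $\kappa(\gamma)$ is hyperbolic, with eigenvector $v$ and eigenvalue $\pm a$. Then $p_v\circ\gamma=a^2p_v$, so $\tau_v\circ\gamma=a^2\tau_v+b$ with $b\in\R$. Consequently
\begin{equation}\label{trace}
\tr\Ad\kappa'(\gamma)=\tr\Ad\kappa(\gamma).
\end{equation}
For arbitrary $\gamma$, non-elementarity provides $\gamma_1$ such that $\kappa(\gamma\gamma_1^l)$ is hyperbolic for all large $l$. The two sides of \eqref{trace} at $\gamma\gamma_1^l$ are exponential polynomials in $l\in\Z$. They agree for large $l$, and hence for $l=0$. Since $\Ad\kappa$ is absolutely irreducible, $\kappa$ and $\kappa'$ are conjugate in $\mathrm{PGL}(2,\R)$. Compose $\tau$ with the conjugating element.
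\end{proof}

\begin{theorem}\label{main2}
Every invariant surface on which the action is not linearizable satisfies (i) or (ii) of Theorem \ref{C}.
\end{theorem}
\begin{proof}
Proposition \ref{ident} identifies $Y$. Let $\tau$ be the map of Proposition \ref{period}. Both types of surface have an automorphism reversing the orientation of $\T$. After changing the identification of $Y$, we may therefore assume that $\tau$ takes values in $\mathbb H$.

We now return to the original base $S$ of Section \ref{form}. The representation $\kappa$ factors through $\pi_1(S)$. Thus $\tau$ is defined on the complement of a proper analytic subset of $\wS\times\mathrm{Gr}$. It extends by the Riemann extension theorem and is constant along $\mathrm{Gr}$, so it descends to $\wS$.

After a finite \'etale cover, $\kappa(\Gamma)$ lies in the level two subgroup $\bar\Gamma(2)$. Then $\tau$ induces a non-constant holomorphic map
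$$\lambda:S\to\mathbb H/\bar\Gamma(2)=\mathbb P^1\setminus\{0,1,\infty\}$$
with $\lambda_*=\kappa$. It is algebraic by the great Picard theorem.

For the torus, the lattice in $\T$ is $H_1(Y,\Z)$. A further double cover removes the sign ambiguity and gives (i). For the cubic, the Vieta involutions act on $\T$ as the reflections in the sides of an ideal Farey triangle. Their even words have finite index in $\Aut(Y)$ and realize $\bar\Gamma(2)$ as the monodromy group of Painlev\'e VI \cite{CL}. Passing to the preimage of this subgroup gives (ii).
\end{proof}

\begin{example}\label{occur}
The rank one character variety of the Legendre family gives case (i). For case (ii), take the $\mathrm{SL}(2,\C)$ local systems on $\mathbb P^1\setminus\{0,1,t,\infty\}$ with fixed non-central local monodromies of finite order. They form a Fricke cubic. After a finite base change, pull them back to a family of branched covers which kills the local monodromies. This gives a finite equivariant map onto an invariant surface in the character variety of a compact curve. The normalization of this surface is not a torus, since a Fricke cubic has no non-constant units.
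\end{example}

\end{document}
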